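\documentclass[11pt,twoside]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\allowdisplaybreaks

\def\rr{{\mathbb R}}
\def\hh{{\mathbb H}}
\def\cc{{\mathcal C}}
\def\cd{{\mathcal D}}
\def\cg{{\mathcal G}}
\def\cs{{\mathcal S}}
\def\dz{\delta}
\def\gz{\gamma}
\def\tz{\theta}
\def\lz{\lambda}
\def\az{\alpha}
\def\vz{\varphi}
\def\ent{{\mathsf H}}
\def\mi{{\mathsf I}}
\def\ric{{\rm Ric}}
\def\ls{\lesssim}
\def\gs{\gtrsim}
\newcommand{\step}[1]{\bigskip\noindent\emph{#1}\par\smallskip}
\newcommand{\claim}[2]{\medskip\noindent\textsc{Claim #1:} {\itshape #2}\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf On the Dimension of Nikodym Sets in Three-Dimensional Manifolds
\footnotetext{\hspace{-0.35cm}
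2020 {\it Mathematics Subject Classification:} Primary 28A78; Secondary 42B25 $\cdot$ 53C22
\endgraf {\it Key words and phrases:} Nikodym set, curved Kakeya problem, restricted projection, Hausdorff dimension, Heisenberg group.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{13.5cm}\small
{\noindent{\bf Abstract.} We prove that for a generic Riemannian metric on a three-dimensional manifold, every Nikodym set has Hausdorff dimension $3$. More generally, under Sogge's chaotic curvature condition, the union of a $d$-dimensional family of geodesic segments has dimension $\min\{3,1+d\}$. Both conclusions hold in the first Heisenberg group with its left invariant Riemannian metric.}
\end{minipage}
\end{center}

\section{Introduction}

The Nikodym problem asks how small a set can be if it contains a substantial part of a line through each point of a set of positive measure. In $\rr^3$, Wolff \cite{w95} proved that such a set has dimension at least $5/2$, and the Kakeya estimate of Wang-Zahl \cite{wz25} shows that it has dimension $3$.

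The question makes sense for geodesics as well. In this paper $M$ is a smooth Riemannian manifold of dimension three, and $\dim$ denotes Hausdorff dimension.

\begin{defn}\label{d1}
A set $E\subset M$ is a Nikodym set if there is a set of positive measure in $M$, each point of which lies on a geodesic segment meeting $E$ in a set of positive length.
\end{defn}

The answer now depends on the metric. Following Bourgain's examples for oscillatory integrals \cite{b91}, Minicozzi-Sogge \cite{ms97} found metrics having Nikodym sets of dimension $2$. Sogge \cite{s99} extended the bound $5/2$ to constant curvature, and obtained the bound $7/3$ under a condition which he called chaotic curvature. Gao-Liu-Xi \cite{glx25} reduced the case of constant curvature to the Euclidean one, so that case is settled by \cite{wz25}. For variable curvature and related families of curves, there are further partial results by Dai-Gong-Guo-Zhang \cite{dggz24} and Nadjimzadah \cite{n25}. As far as we know, even the bound $5/2$ has not been reached for generic metrics.

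We need Sogge's condition only at almost every point of a geodesic.

\begin{defn}\label{d2}
A unit vector $v$ is chaotic if there is no orthonormal basis $e_1,e_2$ of $v^\perp$ with
$$\ric(e_1,e_2)=(\nabla_v\ric)(e_1,e_2)=0.$$
The metric is almost everywhere chaotic if, along every geodesic, almost every tangent vector is chaotic.
\end{defn}

Our main result determines the dimension of Nikodym sets for such metrics.

\begin{thm}\label{thm1}
If the metric is almost everywhere chaotic, then every Nikodym set in $M$ has Hausdorff dimension $3$. On any three-dimensional manifold, the almost everywhere chaotic metrics form a residual set in the Whitney $C^\infty$ topology.
\end{thm}

This is a special case of a statement about arbitrary families. If $\cg$ is a family of geodesic segments, we define $\dim\cg$ by requiring that the set of unit tangent vectors of its members have dimension $1+\dim\cg$.

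\begin{thm}\label{thm2}
Let $\cg$ be a nonempty family of geodesic segments and let $E\subset M$. Suppose that for every $\gz\in\cg$ the set
$$\{t \ | \ \gz(t)\in E \text{ and } \gz'(t) \text{ is chaotic}\}$$
has positive measure. Then $\dim E\ge\min\{3,1+\dim\cg\}$.
\end{thm}

The bound is sharp, since the union of $\cg$ is a Lipschitz image of its set of tangent vectors. Some curvature assumption is necessary, as the lines in a plane of $\rr^3$ show. We record two consequences.

\begin{cor}\label{cor1}
Equip the first Heisenberg group $\hh$ with its standard left invariant Riemannian metric. If $E\subset\hh$ meets every member of a nonempty family $\cg$ of geodesic segments in positive length, then $\dim E\ge\min\{3,1+\dim\cg\}$. In particular, Nikodym sets in $\hh$ have dimension $3$.
\end{cor}

\begin{cor}\label{cor2}
Let $M$ be compact and almost everywhere chaotic. Let $m$ be a probability measure on the unit tangent bundle which is invariant under the geodesic flow, and let $m_0$ be its projection to $M$. Then $\dim m_0=\min\{3,\dim m\}$, where $\dim m=\inf\{\dim A \ | \ m(A)>0\}$.
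\end{cor}

For families of horizontal lines, the dimension formula in Corollary \ref{cor1} is due to F\"assler-Orponen \cite{fo23}; see also Katz-Wu-Zahl \cite{kwz23}. The analogue of Corollary \ref{cor2} for surfaces is a theorem of Ledrappier-Lindenstrauss \cite{ll03}, and it fails for general manifolds of dimension three \cite{jjl05}.

We view slices as projections, as Liu \cite{l22} did for Kakeya sets in $\hh$. A geodesic is identified with a point of $\rr^4$. The slices of a union of geodesics then become the images of one parameter set under a one-parameter family of maps. A Marstrand-type theorem for this restricted family gives the dimension of the slices, and the co-area inequality finishes the argument. In \cite{l22} the maps take values in a line, and the projection theorem is that of K\"aenm\"aki-Orponen-Venieri \cite{kov17}. Here they take values in a plane, and the required projection theorem (Theorem \ref{thm3}) is the main work of the paper.

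To prove it, we consider the entropy of a typical point and tangent direction as a function of two scales. If the theorem fails, there is a pair of scales at which the geodesics overlap without filling space. The Wang-Zahl estimate then groups them into thin planks, which are as long as the curvature permits. Differentiability of the entropy makes the planes of these planks more rigid than their thickness suggests. Comparing the planes at two points of one geodesic contradicts the curvature condition.

Several ingredients are borrowed. Planes and grains go back to Katz-\L aba-Tao \cite{klt00}, and the greedy choice of convex sets comes from \cite{wz25}. Multiscale entropy in projection problems was developed by Hochman-Shmerkin \cite{hs12}, and branching functions of several scales in phase space appear in Cohen-Pohoata-Zakharov \cite{cpz25}. The rotation of planes along curves was exploited in \cite{s99,kwz23,n25}.

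We prove no maximal function estimate, and our argument does not apply to geodesics along which the Ricci form has parallel eigenvectors in the normal plane. The following question therefore remains.

\begin{prob}
Does every Nikodym set in a real analytic Riemannian manifold of dimension three have Hausdorff dimension $3$?
\end{prob}

Section 2 contains the geometric background, the duality and the results that we quote. Section 3 proves the projection theorem, and Section 4 deduces the statements above.

\section{Preliminaries}

We normalise the curvature tensor so that Jacobi fields satisfy $J''+R(J,\gz')\gz'=0$. If $v,e_1,e_2$ are orthonormal, then $\langle R(e_1,v)v,e_2\rangle=\ric(e_1,e_2)$, and likewise for the derivatives along $v$. For the plane $\Phi={\rm Span}(v,e_1)$ we put
$$\beta(v,\Phi)=|\ric(e_1,e_2)|,$$
and we call $\Phi$ an eigenplane of $v$ if $\beta(v,\Phi)=0$.

If $v$ is chaotic, then $\ric$ has distinct eigenvalues on $v^\perp$. Indeed, otherwise an eigenbasis of $\nabla_v\ric$ would violate Definition \ref{d2}. Hence the chaotic vectors form an open set, on which there are locally two smooth fields of eigenplanes. Locally, $\beta(v,\Phi)$ is comparable to the angle between $\Phi$ and the nearer eigenplane.

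\begin{lem}\label{lem1}
Let $(s,y)\in\rr\times\rr^2$ be normal coordinates at a point $o$ with respect to an orthonormal frame $e_0,e_1,e_2$. The geodesics $y=y(s)$ with $s,y,y'$ small satisfy
\begin{equation}\label{ode}
y''=A(s,y,y')(y-sy'),
\end{equation}
where $A$ is a $2\times2$ matrix depending smoothly on all the data. Moreover:
\begin{enumerate}
\item[(1)] $A(0,0,y')\xi$ is the projection of $-\frac23R(\xi,\dot x)\dot x$ to $e_0^\perp$ along $\dot x=(1,y')$;
\item[(2)] $\partial_sA(0,0,0)\xi=-\frac12(\nabla_{e_0}R)(\xi,e_0)e_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Write the geodesic equation as $y''=f(s,y,y')$. Lines through the origin are geodesics, so $f(s,sy',y')=0$. This gives \eqref{ode} with $A=\int_0^1\partial_yf(s,sy'+u(y-sy'),y')\,du$. Part (1) follows from the expansion $\Gamma_x(\dot x,\dot x)=\frac23R(x,\dot x)\dot x+O(|x|^2)$ of the Christoffel symbols.

For (2), let $R(s)$ be the Jacobi operator along the $s$-axis in a parallel frame. A variation $y$ of the axis corresponds to the Jacobi field $Uy$, where $(sU)''=-sRU$ and $U(0)=I$. Thus $U=I-\frac{s^2}6R(0)-\frac{s^3}{12}R'(0)+O(s^4)$. The Jacobi equation for $Uy$ reads $y''=\frac2sU^{-1}U'(y-sy')$. Hence $A(s,0,0)=-\frac23R(0)-\frac s2R'(0)+O(s^2)$.
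\end{proof}

We next describe the duality. Given a chaotic vector, choose coordinates in $\rr\times\rr^2$ in which it points along the first axis. The nearby geodesics are graphs
$$\gz_x(t)=(t,\pi_t(x)),\qquad t\in I,\quad x\in B\subset\rr^4,$$
where $x$ consists of the position and the slope at $t=0$. We take the interval $I$ and the ball $B$ so small that the tangent vectors of these curves lie in a small compact set of chaotic vectors. We call this a flow box. For $Z\subset B$, the slice of $\bigcup_{x\in Z}\gz_x$ at height $t$ is $\pi_t(Z)$.

\begin{thm}\label{thm3}
In a flow box, let $\mu$ be a probability measure on $B$ with $\mu(B(x,r))\le Cr^\sigma$ for all $x$ and $r$, where $0<\sigma\le2$. Then for almost every $t\in I$, the measure $\pi_t\mu$ vanishes on every set of dimension less than $\sigma$.
\end{thm}

The proof uses the following estimate \cite[Theorem 1.2 and Corollary 1.10]{wz25}.

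\begin{thm}\label{wz}
For every $\epsilon>0$ there is $C$ such that the following holds for small $\varrho>0$. Let $\mathbb T$ be a set of essentially distinct $\varrho$-tubes of unit length in the unit ball of $\rr^3$. Suppose that every convex set $W$ contains at most $\Delta|W|\varrho^{-2}$ of them. If $Y(T)\subset T$ are measurable and $|Y(T)|\ge\kappa|T|$, then
$$\Big|\bigcup_{T\in\mathbb T}Y(T)\Big|\ge\varrho^\epsilon\kappa^C\Delta^{-1}\varrho^2\,\#\mathbb T.$$
\end{thm}

The co-area inequality \cite{eh43} will be used in this form.

\begin{thm}\label{coarea}
If $E\subset\rr\times\rr^2$, $E_t=\{y \ | \ (t,y)\in E\}$ and $\az\ge0$, then
$\int^*\mathcal H^\az(E_t)\,dt\le C\mathcal H^{\az+1}(E)$.
\end{thm}

Finally we set up a calculus of entropy exponents. Let $\dz$ run through a sequence tending to $0$, with a probability space for each $\dz$. In the rest of this section and in Section 3, the notations $f\ls g$ and $f=O(g)$ mean $|f|\le\dz^{-o(1)}g$, uniformly on the space. We write $f\approx g$ if $f\ls g\ls f$.

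A \emph{variable} is a random variable with at most $\dz^{-C}$ values, for some fixed $C$. A variable $Z$ is \emph{regular} if, for some number $\ent(Z)$, it takes $\ls\dz^{-\ent(Z)}$ values, each with probability $\ls\dz^{\ent(Z)}$. To \emph{refine} means to pass to a subsequence and to replace the probability measure $\mathbb P$ by a probability measure $\mathbb P'\ls\mathbb P$. A regular variable remains regular after refining, with the same value of $\ent$.

By dyadic pigeonholing, any variable becomes regular after refining. Similarly, any nonnegative function $\ls1$ becomes $\approx\dz^e$ for some $e\in[0,\infty]$, where $e=\infty$ means that it is smaller than every power of $\dz$. A diagonal argument handles countably many variables at once. Whenever we introduce new variables, we refine so that all tuples of the variables in use are regular.

The number $\ent(Z)$ is the limit of the Shannon entropy of $Z$ divided by $\log(1/\dz)$. Therefore
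$$\ent(Z|W)=\ent(Z,W)-\ent(W)\quad\text{and}\quad\mi(Z;Y|W)=\ent(Z|W)-\ent(Z|Y,W)$$
obey Shannon's inequalities. We say that $W$ \emph{determines} $Z$ if $\ent(Z|W)=0$.

\begin{lem}\label{lem2}
\begin{enumerate}
\item[(1)] If each value of $W$ occurs with $\ls\dz^{-u}$ values of $Z$, then $\ent(Z|W)\le u$.
\item[(2)] If $Z$ is determined by $(Y_1,W)$ and by $(Y_2,W)$, then $\ent(Z|W)\le\mi(Y_1;Y_2|W)$.
\item[(3)] Draw a second sample, conditionally independent of the first given $W$, and let $Z'$ be the value of $Z$ for it. After refining, both samples have the original exponents, and $\ent(Z,Z'|W)=2\ent(Z|W)$.
\item[(4)] Suppose that the law of a random pair $(\xi,t)$ is $\ls$ that of a pair in which $t$ is uniform on an interval $J=J(\xi)$. Then, outside an event of probability $o(1)$, the conditional density of $t$ given $\xi$ is $\ls|J|^{-1}$. Hence $\ent(Y|Z)\ge u$ whenever $Z$ is a function of $\xi$ and, for fixed $\xi$, each value of $Y$ confines $t$ to a set of measure $\ls\dz^u|J|$.
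\end{enumerate}
\end{lem}

\begin{proof}
Parts (1) and (2) are standard properties of entropy. In (3), both marginals equal $\mathbb P$. Discard the values of $W$ whose probability is not $\gs\dz^{\ent(W)}$; their total probability is $o(1)$. Each remaining value of $(W,Z,Z')$ has probability $\ls\dz^{2\ent(W,Z)-\ent(W)}$. This gives one inequality, and subadditivity gives the other. For (4), note that the density of the law of $\xi$ with respect to the comparison law is less than $\epsilon$ with probability at most $\epsilon$.
\end{proof}

\section{Proof of Theorem \ref{thm3}}

We shall prove the following discretised statement.

\medskip
\noindent$(*)$ \emph{If $0<\sigma'<\sigma$, there is $\epsilon>0$ such that, for all small dyadic $\dz$ and every union $E$ of at most $\dz^{-1-\sigma'}$ dyadic $\dz$-cubes,}
$$(\mu\times\mathcal L^1)\{(x,t) \ | \ \gz_x(t)\in E\}\le\dz^\epsilon.$$

To see that this suffices, fix $\sigma''<\sigma'$. Let $m_k(t)$ be the largest $\pi_t\mu$-measure of a union of at most $2^{k\sigma''}$ dyadic squares of side $2^{-k}$. In each dyadic interval of length $2^{-k}$, choose $t$ nearly maximising $m_k$, and thicken the corresponding squares by a constant factor. Then $(*)$ gives $\int m_k\,dt\le C2^{-k\epsilon}$ for large $k$. Thus $\sum_km_k(t)<\infty$ for almost every $t$. For such $t$, the measure $\pi_t\mu$ vanishes on all sets of dimension less than $\sigma''$. Letting $\sigma''\to\sigma$ proves the theorem.

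Suppose that $(*)$ fails. Then along a sequence $\dz\to0$ there are sets $E$ for which the measure in $(*)$ is $\dz^{o(1)}$. Let $(X,t)$ be distributed according to the normalised restriction of $\mu\times\mathcal L^1$ to $\{\gz_x(t)\in E\}$. Lemma \ref{lem2}(4) applies to this pair.

\step{Step 1. Choice of scales.}

Let $[t]_u$ be the dyadic interval of length comparable to $\dz^u$ containing $t$. Let $P_a$ be the dyadic cube of side comparable to $\dz^a$ containing $\gz_X(t)$. Let $V_b$ be the dyadic square of side comparable to $\dz^b$ containing the \emph{slope} $\partial_t\pi_t(X)$. Refine so that their tuples are regular for rational parameters; by monotonicity they are then regular for all parameters. Put
$$F(a,b)=\ent(P_a,V_b),\qquad 0\le a,b\le1.$$
This function is nondecreasing and Lipschitz, and it is $3$-Lipschitz in $a$. Its increments in $a$ are nonincreasing in $b$. The assumptions on $\mu$ and $E$ give
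\begin{equation}\label{F}
F(a,a)\ge(1+\sigma)a,\qquad F(1,0)\le1+\sigma'.
\end{equation}
Call $(a,b)$ \emph{critical} if $0<b<a<1$ and $F$ is differentiable there, with $\partial_aF<3$ and $\partial_bF>0$. At a critical pair, for every admissible $u>0$,
\begin{align}
\ent(P_a|P_{a-u},V_b)&<3u,\label{def}\\
\ent(V_{b+u}|P_a,V_b)&>0.\label{bush}
\end{align}

\claim{I}{There are $a,b,h$ with $0<1000h<\min\{b,a-b,1-a\}$ such that $(a,b)$, $(a+3h,b)$, $(a,b+8h)$ and $(a+3h,b+8h)$ are critical, and
\begin{equation}\label{eta}
\ent(V_{b+2h}|P_{a+3h},V_{b+h})>2\eta,\quad\text{where }\ \eta=\mi(P_{a+3h};V_{b+8h}|P_a,V_b).
\end{equation}}

\begin{proof}[Proof of \textsc{Claim I}]
Suppose that the critical pairs form a null set. Consider the set of $a$ at which $F(\cdot,0)$ has derivative less than $3$. For almost every such $a$ and almost every $b<a$, we have $\partial_aF(a,b)<3$ and hence $\partial_bF(a,b)=0$. Therefore $F(a,0)=F(a,a)\ge(1+\sigma)a$. Let $a^*$ be the essential supremum of this set, or $0$ if the set is null. Then
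$$F(1,0)\ge(1+\sigma)a^*+3(1-a^*)\ge1+\sigma,$$
contrary to \eqref{F}.

Thus the critical pairs have positive measure. By Fubini's theorem, one of them is a density point of the critical set along each of the directions $(3,0)$, $(0,8)$ and $(3,8)$. The four pairs are then critical for arbitrarily small $h$. By differentiability, the left side of \eqref{eta} is $h\,\partial_bF(a,b)+o(h)$, while $\eta=o(h)$.
\end{proof}

We fix such an $h$ and put $K=\dz^{-h}$. Two consequences of \eqref{bush} will be used repeatedly. Let $(a,b)$ be any critical pair, and suppose that $(P_a,V_b)$ determines $W$.

\smallskip
\noindent\emph{Spread.} After refining, each value of $(P_a,V_b,W)$ is shared by two samples whose slopes are $\approx\dz^b$ apart. Here the two samples belong to the space before this refinement, so they satisfy all relations established earlier. To see this, pigeonhole the diameter of the set of slopes occurring with a given value. If it is $\approx\dz^e$ with $e>b$, then \eqref{bush} fails.

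\smallskip
\noindent\emph{Alignment.} If $(P_a,V_b,W)$ confines the slope to each of two strips of width $\ls w$, then after refining the strips make an angle $\ls w\dz^{-b}$. This follows from spread.

\step{Step 2. Cells and their charts.}

In Steps 2 and 3, $(a,b)$ is any of the critical pairs in \textsc{Claim I}, and $0\le c\le\tau$ are numbers with $a=b+c+3\tau$. Put
$$\tz=\dz^b,\qquad\lz=\dz^c,\qquad T=\dz^\tau,\qquad\rho=T^2.$$
Note that $T\le\lz$ and $K^{10}(\tz+T)\le1$. Fix one of the two fields of eigenplanes and call it $\Phi_*$. The \emph{trace} of a plane is its line of intersection with $\{dt=0\}$.

Let $t_0$ be the left endpoint of $[t]_\tau$. Round the trace of $\Phi_*(\gz_X'(t_0))$ to a $\lz$-net of directions. Tile $\rr^2$ by $\tz T\times\lz\tz T$ rectangles, and also by $\tz\times\lz\tz$ rectangles, with long sides in the rounded direction. The \emph{cell} $\cc$ is the variable recording $[t]_\tau$, the rounded direction, the tile of the first kind containing $\pi_{t_0}(X)$, and the tile of the second kind containing the slope at $t_0$. It is a function of $(X,[t]_\tau)$.

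Choose one geodesic in each cell, and let $o$ be its point at time $t_0$. Take normal coordinates $(\hat s,\hat y)=(\hat s,\hat p,\hat n)$ at $o$, with $e_0$ tangent to this geodesic and ${\rm Span}(e_0,e_1)=\Phi_*(e_0)$. At time $t_0$, every geodesic of the cell satisfies
$$|\hat s|\ls T,\quad|\hat p|\ls\tz T,\quad|\hat p'|\ls\tz,\quad|\hat n|\ls\lz\tz T,\quad|\hat n'|\ls\lz\tz.$$
Indeed, the differential of the coordinate change varies by $O(\tz T)$ over the relevant tile, and $T\le\lz$. Since $\hat y''=O(\tz T)$ by \eqref{ode}, these bounds persist on $[t]_\tau$. The \emph{chart} of the cell is
$$(s,y)=(s,p,n)=\Big(\frac{\hat s}T,\frac{\hat p}{\tz T},\frac{\hat n}{\lz\tz T}\Big).$$

\claim{II}{Suppose that $(P_a,V_b)$ determines $\cc$. After refining, the geodesics of each cell satisfy
\begin{equation}\label{nf}
y''=\rho\,G(s,y,y')+O(\rho(\tz+T)),\qquad G(s,y,y')=\mathbf A(s,p')(y-sy'),
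\end{equation}
where
$$\mathbf A(s,p')=\begin{pmatrix}A_1&0\\k_1p'+k_2s&A_2\end{pmatrix}.$$
The constants depend only on the cell, $A_1,A_2,k_1$ are $O(1)$, and $|k_2|\approx T/\lz$.}

\begin{proof}[Proof of \textsc{Claim II}]
Let $D={\rm diag}(1,\lz)$. In the chart, \eqref{ode} becomes $y''=\rho D^{-1}AD(y-sy')$. By the choice of frame, $A(0,0,0)$ is diagonal. On the cell, $A$ differs from this matrix by $O(\tz+T)$, which takes care of all entries except the lower left one.

By Lemma \ref{lem1}(1), $A_{21}(0,0,(\hat p',0))=m_1\hat p'$ for a constant $m_1$. By Lemma \ref{lem1}(2) and the chaotic condition, $m_2=\partial_sA_{21}(0,0,0)$ satisfies $|m_2|\approx1$. Taylor's formula gives
$$A_{21}=m_1\hat p'+m_2\hat s+O(\lz\tz+\tz T+T^2).$$
So \eqref{nf} holds with $k_1=m_1\tz/\lz$ and $k_2=m_2T/\lz$.

It remains to bound $k_1$, and we may assume $c>0$. For every geodesic of the cell, $\Phi_*$ at time $t_0$ is within $O(\lz)$ of $\{d\hat n=0\}$. Since $\beta$ is Lipschitz and vanishes on eigenplanes, $|m_1\hat p'|\ls\lz$. By spread, the cell contains two geodesics whose values of $\hat p'$ are $\approx\tz$ apart. Hence $|m_1|\tz\ls\lz$.
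\end{proof}

We also need a chart on a shorter time interval. The \emph{subcell} $\cs$ records $\cc$, the interval $[t]_{\tau+h}$, and the $K^{-1}$-cube of the chart containing the point of $\gz_X$ at the left endpoint of this interval. Let $(s_*,y_*)$ be the centre of the cube. Since $G$ has degree at most two in $y'$, there is a homogeneous quadratic map $q:\rr^3\to\rr^2$ with $2q(1,y')=G(s_*,y_*,y')$ for all $y'$. Put
$$z=y-\rho\,q(s-s_*,y-y_*).$$
By \eqref{nf}, the geodesics of the subcell satisfy
\begin{equation}\label{z}
z=y+O(\rho K^{-2}),\qquad z'=y'+O(\rho K^{-1}),\qquad z''=O(\rho K^{-1})
\end{equation}
for $|s-s_*|\ls K^{-1}$. If $y$ and $\tilde y=y+w$ are two of them with $|w|,|w'|\ls K^{-1}$, then differentiating $q$ gives
\begin{equation}\label{zdiff}
\tilde z'-z'=w'-\frac\rho2\,G_{y'}(s,y,y')\,w+O(\rho K^{-2}).
\end{equation}
The chart of the subcell is $K(s-s_*,z-y_*)$.

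\step{Step 3. Planks.}

Let $\cd$ be either $\cc$ or $\cs$, and write $(S,Z)$ for its chart. In the two cases put, respectively,
$$(\bar a,\bar\tau,r)=(a,\tau,2\tau)\qquad\text{and}\qquad(\bar a,\bar\tau,r)=(a+3h,\tau+h,2\tau+2h).$$
Then $\bar a=b+c+\bar\tau+r$. Let $Q_u$ be the dyadic $\dz^u$-cube of the chart containing $\gz_X(t)$. Once \textsc{Claim II} applies, both charts have the following properties.
\begin{enumerate}
\item[(a)] On $[t]_{\bar\tau}$ we have $|S|,|Z|,|Z'|\ls1$, $|Z''|\ls\dz^r$ and $dS/dt\approx\dz^{-\bar\tau}$.
\item[(b)] For $0\le u\le r$, the cube $Q_{r-u}$ is comparable to a box of dimensions $\dz^{\bar a-u}(\dz^{-b-c}\times\dz^{-c}\times1)$ in the coordinates $(\hat s,\hat p,\hat n)$. In particular, $\ent(P_{\bar a-u}|\cd,Q_{r-u})\le b+2c$, and $(\cd,P_{\bar a})$ determines $Q_r$.
\item[(c)] Given $\cd$ and $P_{b+u}$, knowledge of $Z'$ up to $\dz^u$ gives the slope up to $O(\dz^{b+u})$.
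\end{enumerate}

\claim{III}{Suppose that $(\bar a,b)$ is critical, that $(P_{\bar a},V_b)$ determines $\cd$, and that
\begin{equation}\label{full}
\ent(P_{\bar a}|\cd,Q_r)=b+2c.
\end{equation}
After refining, there is a function $\Pi=(\vz,\az_0,\az_1)$ of $(X,[t]_{\bar\tau})$, with values in a $\dz^r$-net of $S^1\times\rr^2$, which has the following properties. With $\vz=(\vz_p,\vz_n)$ and $N=(-\vz_n,\vz_p)$,
\begin{equation}\label{plank}
|N\cdot Z-\az_0-\az_1S|+|N\cdot Z'-\az_1|\ls\dz^r\quad\text{on }[t]_{\bar\tau},
\end{equation}
\begin{equation}\label{plankent}
\ent(\Pi|P_{\bar a},V_b)=0,\qquad\ent(P_{\bar a}|\cd,\Pi)=b+2c+2r.
\end{equation}
Moreover, $|\vz_p|\approx1$ if $c>0$, and $(P_{\bar a},\cd,\Pi)$ confines the slope to a strip of width $\ls\dz^{\bar a-\bar\tau}$.}

We call $\Pi$ a \emph{plank} at $(\bar a,b)$.

\begin{proof}[Proof of \textsc{Claim III}]
For $0<u\le r$, properties (b) and (c), together with \eqref{full} and \eqref{def}, give
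\begin{equation}\label{def2}
\ent(Q_r|\cd,Q_{r-u})=\ent(P_{\bar a}|\cd,Q_{r-u})-(b+2c)\le\ent(P_{\bar a}|P_{\bar a-u},V_b)<3u.
\end{equation}

By (a), the curve is within $O(\dz^r)$ in $C^1$ of a line $\ell$ from a $\dz^r$-net, and $\ell$ is a function of $(X,[t]_{\bar\tau})$. Lemma \ref{lem2}(4) gives $\ent(Q_r|\cd,\ell)=r$. We regard the lines as $\dz^r$-tubes. Up to factors $\dz^{o(1)}$, they are essentially distinct and lie in the unit ball.

For each value of $\cd$, choose a convex set $W$ maximising the density $\dz^{2r}\#\{\ell\subset W\}/|W|$. Remove the tubes that it contains, and repeat until no tube is left. This assigns a set $W$ and a density to every tube. Refine so that the density is $\approx\dz^{-m}$ and $W$ has dimensions $\approx\dz^{x_1}\times\dz^{x_2}\times1$, where $r\ge x_1\ge x_2\ge0$. The sets of tubes assigned to distinct $W$ are disjoint, so
\begin{equation}\label{count}
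\ent(\cd,W)\le\ent(\cd,\ell)-m-(2r-x_1-x_2).
\end{equation}

The densities do not increase during the selection. Hence the surviving tubes have density $\ls\dz^{-m}$ in every convex set. Each pair $(\cd,\ell)$ occurs with $\ls\dz^{-r}$ cubes $Q_r$. By regularity, $\gs\dz^{-\ent(\cd,\ell)}$ of these pairs occur with $\gs\dz^{-r}$ cubes. Apply Theorem \ref{wz} to such pairs for each value of $\cd$, and sum. We obtain
$$\ent(\cd,Q_r)\ge\ent(\cd,\ell)+r-m\ge\ent(\cd,W)+3r-x_1-x_2,$$
where the second inequality is \eqref{count}. On the other hand, $\ent(Q_r|\cd,W)\le3r-x_1-x_2$ by volume. It follows that
\begin{equation}\label{W}
\ent(W|\cd,Q_r)=0,\qquad\ent(Q_r|\cd,W)=3r-x_1-x_2.
\end{equation}

Since $\ent(Q_{x_1}|\cd,W)\le2x_1-x_2$, we get $\ent(Q_r|\cd,Q_{x_1})\ge3(r-x_1)$. Thus \eqref{def2} forces $x_1=r$. Next, $W$ gives $Z'$ up to $O(\dz^{x_2})$, and $(P_{\bar a},V_b)$ determines $W$. Thus (c) and \eqref{bush} force $x_2=0$.

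So $W$ is a slab of thickness $\approx\dz^r$. Let $\Pi$ consist of the rounded coefficients of its central plane. Then \eqref{plank} holds. The identities \eqref{W} remain true with $\Pi$ in place of $W$, and together with \eqref{full} they give \eqref{plankent}.

If $c>0$, spread gives two values of $Z'$ whose difference is $O(1)$, has $p$-component $\approx1$ in size, and lies within $O(\dz^r)$ of $\rr\vz$. Hence $|\vz_p|\approx1$. Undoing the scaling in \eqref{plank} now gives a strip of width $\ls\lz\tz\dz^r=\dz^{\bar a-\bar\tau}$. Here we use that, at a fixed point, a change of coordinates acts projectively on slopes.
\end{proof}

\step{Step 4. Making the planks as long as possible.}

From now on $(a,b)$ is the first pair in \textsc{Claim I}.

We begin by applying \textsc{Claims II} and \textsc{III} to cells with $c=0$, at each of the pairs $(a,b)$, $(a+3h,b)$ and $(a,b+8h)$. Let us check the hypotheses at the first pair; the others are the same. Smooth dependence of geodesics on their initial data shows that $(P_a,V_b)$ determines the cell. Also, $X$ and $[t]_{a-b}$ leave $O(1)$ choices for $Q_r$, so \eqref{full} follows from Lemma \ref{lem2}(4). We call the resulting three planks \emph{short}.

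At a given sample, each plank defines a plane through the tangent vector $v$ of $\gz_X$ at $t$, whose trace is the direction of the strip. Let $\Phi_1$ be this plane for the short plank at $(a,b)$. By alignment, the planes of the other two short planks are within $O(\dz^{(a-b)/2})$ of $\Phi_1$. Refine so that
\begin{equation}\label{c0}
\beta(v,\Phi_1)\approx\dz^{c_0},\qquad c_0\in[0,\infty],
\end{equation}
and so that the eigenplane nearer to $\Phi_1$ always belongs to the same field. We take this field as $\Phi_*$. Define
$$c=\min\Big\{c_0,\frac{a-b}4\Big\},\qquad\tau=\frac{a-b-c}3=\max\Big\{\frac{a-b-c_0}3,\frac{a-b}4\Big\}.$$
Define $c',\tau'$ in the same way with $b+8h$ in place of $b$. Then $c\le\tau$, $c'\le\tau'$ and
\begin{equation}\label{longer}
\tau'\le\tau-2h.
\end{equation}

\claim{IV}{The hypotheses of \textsc{Claims II} and \textsc{III} hold in the following three cases: the cell with parameters $c,\tau$ at $(a,b)$; its subcell, at $(a+3h,b)$; and the cell with parameters $c',\tau'$ at $(a,b+8h)$.}

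\begin{proof}[Proof of \textsc{Claim IV}]
We treat the cases together, using the notation of Step 3 for the case at hand. Let $(\cc_1,\Pi_1)$ be the short plank at $(\bar a,b)$ together with its cell. Put $\tau_1=(\bar a-b)/3$ and $T_1=\dz^{\tau_1}$, so that $T_1\le\dz^{\bar\tau}\le T\le\lz$. By \eqref{plank}, there is an affine function $g$ of the normal coordinates of $\cc_1$, with $|\nabla g|\approx1$, such that
$$|g\circ\gz_X|\ls\dz^{\bar a},\qquad|(g\circ\gz_X)'|\ls\tz T_1^2\qquad\text{on }[t]_{\tau_1}.$$
By the choice of $c$, the plane $\ker dg$ is within $O(\lz)$ of $\Phi_*(v)$. Let $\psi$ be its trace at one point of the short plank.

We first show that $(\cc_1,\Pi_1)$ determines $\cd$. Take two geodesics in the same short plank. At a common time in $[t]_{\tau_1}$, their positions differ by a vector of length $O(\tz T_1)$ within $O(\tz T_1^2)$ of $\psi$. Their slopes differ by a vector of length $O(\tz)$ within $O(\tz T_1)$ of $\psi$. Follow both geodesics back to $t_0$. The difference of the slopes changes by $O(\tz T)$, so these statements hold at $t_0$ with $T$ in place of $T_1$. The traces of both eigenplanes remain within $O(\lz)$ of $\psi$. As $T\le\lz$, only $O(1)$ cells are possible. For the subcell, use the same estimates with $T/K$ in place of $T$. In particular, $(P_{\bar a},V_b)$ determines $\cd$.

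It remains to prove \eqref{full}. Every point of the box corresponding to $Q_r$ has the form $\gz_X(t')+\xi$, where
$$|t'-t|\ls\dz^{\bar a-b-c}\le T_1,\qquad|\xi|\ls\dz^{\bar a-c}\le\tz T_1,\qquad|d\hat n(\xi)|\ls\dz^{\bar a}.$$
The planes $\ker d\hat n$ and $\ker dg$ make an angle $O(\lz)$. So at such a point
$$|g|\ls\dz^{\bar a}+\lz|\xi|+|\xi|^2\ls\dz^{\bar a}.$$
Thus the box, whose volume is $\approx\dz^{3\bar a-b-2c}$, lies in an $O(1)$-fold enlargement of the short plank, whose volume is $\ls\tz T_1^2\dz^{\bar a}$. Comparing volumes gives $\ent(\cd,Q_r|\cc_1,\Pi_1)\le4\tau_1-2c$. By \eqref{plankent} for the short plank,
$$\ent(P_{\bar a}|\cd,Q_r)\ge\ent(P_{\bar a}|\cc_1,\Pi_1)-(4\tau_1-2c)=b+2c.$$
The reverse inequality is in (b).
\end{proof}

From now on $\cc,\cs,\tz,\lz,T,\rho$ refer to the parameters $b,c,\tau$. We denote the three planks given by \textsc{Claim IV} by
$$\Pi=(\vz,\az_0,\az_1),\qquad\Pi^f=(\vz^f,\az_0^f,\az_1^f),\qquad\Pi^l,$$
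in the order listed there. Thus $\Pi^f$ is finer than $\Pi$, and $\Pi^l$ is longer. By \eqref{plank},
\begin{equation}\label{lines}
|N\cdot y'-\az_1|\ls\rho,\qquad|N^f\cdot z'-\az_1^f|\ls\rho K^{-2}.
\end{equation}
Apply spread at $(a+3h,b)$ and use \eqref{z}. After refining, and changing the sign of $\Pi^f$ if necessary, we get
\begin{equation}\label{close}
\vz^f=\vz+O(\rho).
\end{equation}

\step{Step 5. Rigidity of the fine planks.}

The pair $\Lambda=(\vz^f,\az_1^f)$ describes the line near which $z'$ lies in \eqref{lines}. We show that it is almost the same for all the fine planks which lie in one subcell and one plank $\Pi$.

\claim{V}{$\ent(\Lambda|\cs,\Pi)\le2\eta$.}

\begin{proof}[Proof of \textsc{Claim V}]
We first prove that
\begin{equation}\label{first}
\ent(\Lambda|P_a,V_b)\le2\eta.
\end{equation}
By \textsc{Claim III} and \eqref{longer}, the strips of $\Pi^l$ and $\Pi^f$ both have width $\ls w_0$, where
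$$w_0=\dz^{a-\tau+2h}=\lz\tz\rho K^{-2}.$$
Choose a point $U$ in the intersection of $V_{b+8h}$ with the strip of $\Pi^l$, depending only on these two sets. Then $(P_a,V_{b+8h})$ determines $U$. By alignment at $(a+3h,b+8h)$, the point $U$ lies within $O(w_0)$ of the strip of $\Pi^f$.

Draw a second sample, conditionally independent given $(P_{a+3h},V_b,\cs,\Pi^f)$, and mark its variables by primes. By Lemma \ref{lem2}(3) and \eqref{bush}, the two slopes are $\approx\tz$ apart after refining, and hence so are $U$ and $U'$. Convert $U$ and $U'$ into values of $z'$ at the centre of $P_a$. We get two points of size $O(1)$, at distance $\gs1$ from each other, and within $O(\rho K^{-2})$ of the line $\Lambda$. They leave $O(1)$ choices for $\Lambda$.

Since $(P_a,V_b)$ determines $\cs$, it follows that $(P_a,V_{b+8h},V'_{b+8h})$ determines $\Lambda$. So does $(P_{a+3h},V_b)$, by \eqref{plankent}. Parts (2) and (3) of Lemma \ref{lem2} now give
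$$\ent(\Lambda|P_a,V_b)\le\mi(P_{a+3h};V_{b+8h},V'_{b+8h}|P_a,V_b)\le2\eta,$$
which is \eqref{first}. We discard the second sample.

Next, $(\cs,\Pi^f)$ determines $\Pi$. Indeed, \eqref{close} gives $\vz$ up to $O(\rho)$, and then \eqref{plank} and \eqref{z} give $\az_1$ and $\az_0$ up to $O(\rho)$.

In the chart of $\cc$, the pair $(\cs,\Pi)$ confines the point to a $K^{-1}\times K^{-1}\times\rho$ box. Hence (b) gives
$$\ent(P_a|\cs,\Pi)\le b+2c+4\tau-2h.$$
The fine plank has thickness $\approx\dz^{a+3h}$ in $M$, so $\ent(P_{a+3h}|P_a,\cs,\Pi^f)\le6h$. By \eqref{plankent},
$$\ent(P_a|\cs,\Pi,\Pi^f)\ge(b+2c+4\tau+4h)-6h.$$
These two bounds show that $\mi(\Pi^f;P_a|\cs,\Pi)=0$. Since $(\cs,P_a)$ determines $V_b$, we conclude that
$$\ent(\Lambda|\cs,\Pi)=\ent(\Lambda|\cs,\Pi,P_a)\le\ent(\Lambda|P_a,V_b)\le2\eta.\qedhere$$
\end{proof}

\step{Step 6. Two points on one geodesic.}

Evaluate $p'$ at time $t_0$, and put
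$$B_0=N\cdot\mathbf A(0,p')\vz,\qquad B_1=N\cdot(\partial_s\mathbf A)\vz=k_2\vz_p^2.$$
These are functions of $(X,[t]_\tau)$. We claim that
\begin{equation}\label{nondeg}
\max\{|B_0|,|B_1|\}\gs1.
\end{equation}
If $c=\tau$, then $|B_1|\approx1$ by \textsc{Claims II} and \textsc{III}. Otherwise $c=c_0<\tau$. By alignment, the plane $\Phi$ of $\Pi$ is within $O(\dz^{(a-b)/2})$ of $\Phi_1$, so \eqref{c0} gives $\beta(v,\Phi)\approx\lz$. In normal coordinates, $\Phi$ is spanned by $(1,\hat y')$ and $(0,D\vz)$, where $D={\rm diag}(1,\lz)$ and $|D\vz|\approx1$. Lemma \ref{lem1}(1) and the proof of \textsc{Claim II} give
$$\lz\approx\beta(v,\Phi)\ls\big|\det\big(A(0,0,\hat y')D\vz,D\vz\big)\big|+T\ls\lz|B_0|+\lz\tz+T.$$
Since $\tz$ and $T/\lz$ are positive powers of $\dz$, this proves \eqref{nondeg}.

Now draw two times $t_1,t_2$, conditionally independent given $(X,[t]_\tau)$. The samples $(X,t_1)$ and $(X,t_2)$ have the same $\cc$ and $\Pi$. Write $s_i,\cs_i,\Lambda_i,\vz_i,N_i$ for the values of $s,\cs,\Lambda,\vz^f,N^f$ at $(X,t_i)$. Lemma \ref{lem2}(4) applies to either time given $X$ and the other time. Together with \eqref{nondeg}, it allows us to assume that
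\begin{equation}\label{sep}
|s_2-s_1|\gs1,\qquad\big|\tfrac32B_0+(s_1+s_2)B_1\big|\gs1.
\end{equation}

Along the curve $y$ of $X$, put $f_0(s)=N\cdot G_y\vz$ and $f_1(s)=N\cdot G_{y'}\vz$. Both $p'$ and $y-sy'$ are constant along this curve up to $O(\rho)$. Therefore
$$f_0(s)=B_0+B_1s+O(\rho),\qquad f_1(s)={\rm const}-B_0s-B_1s^2+O(\rho).$$
Define
$$\Omega_{12}=\frac{N_2\cdot\vz_1}\rho+\int_{s_1}^{s_2}\big[(s-s_1)f_0(s)+f_1(s)\big]\,ds-\frac{s_2-s_1}2f_1(s_2),$$
and define $\Omega_{21}$ by exchanging the indices. Because $N_2\cdot\vz_1=-N_1\cdot\vz_2$, the fine directions cancel in the sum:
\begin{align*}
\Omega_{12}+\Omega_{21}&=(s_2-s_1)\Big[\int_{s_1}^{s_2}f_0\,ds-\frac{f_1(s_2)-f_1(s_1)}2\Big]\\
&=(s_2-s_1)^2\big[\tfrac32B_0+(s_1+s_2)B_1\big]+O(\rho).
\end{align*}
By \eqref{sep}, after refining and possibly renaming the two times, we have
\begin{equation}\label{omega}
|\Omega_{12}|\gs1.
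\end{equation}

In the rest of the proof, variables without a subscript $2$ refer to $(X,t_1)$. Put
$$W_0=(P_{a+3h},V_{b+h},\cs,\Pi,\Pi^f),\qquad W=(W_0,\cs_2,\Lambda_2).$$
Take two samples with the same $W_0$, and let their curves be $y$ and $\tilde y=y+w$. The numbers $s_1,s_2,\Omega_{12}$ below are those of the first sample.

Since $P_{a+3h}$ is the same, $|w(s_1)|\ls\rho K^{-3}$. Since $V_{b+h}$ is the same, the $p$-component of $w'(s_1)$ is $O(K^{-1})$. So is the $n$-component: this is immediate if $c=0$, and follows from \eqref{lines} and $|\vz_p|\approx1$ if $c>0$. Now \eqref{zdiff} and \eqref{lines} give
\begin{equation}\label{init}
w'(s_1)=u\vz_1+O(\rho K^{-2})\quad\text{for some }|u|\ls K^{-1}.
\end{equation}
By \eqref{nf} and \eqref{close}, throughout the cell we have $w=u(s-s_1)\vz+O(\rho)$ and $w'=u\vz+O(\rho)$. Using \eqref{nf} once more,
\begin{equation}\label{lin}
w''=\rho u\big[(s-s_1)G_y+G_{y'}\big]\vz+O(\rho K^{-2}).
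\end{equation}

Suppose in addition that the two samples have the same $W$. By \eqref{lines} and \eqref{z}, in the subcell $\cs_2$ we have $N_2\cdot(\tilde z'-z')(s_2)=O(\rho K^{-2})$. On the other hand, \eqref{zdiff}, \eqref{init} and \eqref{lin} give
$$N_2\cdot(\tilde z'-z')(s_2)=\rho u\,\Omega_{12}+O(\rho K^{-2}).$$
By \eqref{omega}, $|u|\ls K^{-2}$. Hence the two slopes at the first time differ by $O(\tz K^{-2})$, and therefore
\begin{equation}\label{zero}
\ent(V_{b+2h}|W)=0.
\end{equation}

We now bound the same quantity from below. Since $(P_{a+3h},V_{b+h})$ determines $W_0$, \eqref{eta} says that $\ent(V_{b+2h}|W_0)>2\eta$. We saw that $W_0$ fixes the curve up to $O(K^{-1})$ throughout the cell. As there are $O(K)$ choices for $[t_2]_{\tau+h}$, we have $\ent(\cs_2|W_0)\le h$. Lemma \ref{lem2}(4) gives $\ent(\cs_2|W_0,V_{b+2h})\ge h$. Thus $\mi(\cs_2;V_{b+2h}|W_0)=0$. Finally, $\ent(\Lambda_2|\cs_2,\Pi)\le2\eta$ by \textsc{Claim V}. Altogether,
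$$\ent(V_{b+2h}|W)\ge\ent(V_{b+2h}|W_0)-2\eta>0.$$
This contradicts \eqref{zero}. Hence $(*)$ holds, and Theorem \ref{thm3} is proved. \qed

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm2}]
Enlarging $E$ without changing its dimension, we may take it to be Borel. The case $\dim\cg=0$ is trivial. Cover the chaotic vectors by countably many flow boxes. In the $j$-th box consider the Borel set
$$Z_j=\big\{x \ | \ \mathcal L^1\{t \ | \ \gz_x(t)\in E\}>0\big\}.$$
Every member of $\cg$ lies on the continuation of some $\gz_x$ with $x\in Z_j$. The tangent vectors of $\cg$ are therefore covered by countably many Lipschitz images of subsets of the sets $Z_j\times\rr$. Hence $\sup_j\dim Z_j\ge\dim\cg$.

Let $0<\sigma<\min\{2,\dim\cg\}$. By Frostman's lemma, some $Z_j$ carries a measure $\mu$ as in Theorem \ref{thm3}. By Fubini's theorem, $\pi_t\mu(E_t)>0$ for a set of $t$ of positive measure. Theorem \ref{thm3} gives $\dim E_t\ge\sigma$ for almost all of these $t$. Theorem \ref{coarea} then gives $\dim E\ge1+\sigma$, and we let $\sigma$ increase to $\min\{2,\dim\cg\}$.
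\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The segments in Definition \ref{d1} cover a set of dimension $3$. So they form a family of dimension at least $2$, and the first assertion follows from Theorem \ref{thm2}.

For the second assertion, consider the seven equations
\begin{equation}\label{jets}
(\nabla_v^j\ric)(e_1,e_2)=0,\qquad j=0,\dots,6,
\end{equation}
on the space of pairs consisting of an $8$-jet of a metric and an orthonormal frame $v,e_1,e_2$. Take coordinates $x_0,x_1,x_2$ adapted to the frame, and add a multiple of $x_0^{j+2}\,dx_1dx_2$ to the metric. This changes the $j$-th quantity at a nonzero rate and leaves the earlier ones unchanged. Hence the equations are independent. The frames form a three-dimensional family, so the jets for which \eqref{jets} has a solution form a semialgebraic set of codimension at least $4$. By Thom's transversality theorem, a residual set of metrics on a three-dimensional manifold avoids it.

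Take such a metric, a geodesic, and a parallel orthonormal normal frame $e_1,e_2$ along it. Put
$$\zeta(t)=\ric(e_1,e_1)-\ric(e_2,e_2)+2i\,\ric(e_1,e_2).$$
Rotating the frame multiplies $\zeta$ by a unimodular constant. Hence, for every real $\omega$, the function ${\rm Im}(e^{i\omega}\zeta)$ has no zero of infinite order. In particular, the zeros of $\zeta$ are isolated. Where $\zeta\ne0$, the tangent vector fails to be chaotic exactly when $(\arg\zeta)'=0$. Such times cannot accumulate at a point where $\zeta\ne0$, for $\arg\zeta$ would then be constant to infinite order there. So only countably many tangent vectors of the geodesic are not chaotic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
The metric makes the left invariant fields $X_1,X_2,X_3=[X_1,X_2]$ orthonormal. Let $\vartheta$ be the form dual to $X_3$. Then
$$\ric=-\tfrac12\langle\cdot,\cdot\rangle+\vartheta\otimes\vartheta,\qquad\nabla_vX_3=\pm\tfrac12\,v\times X_3.$$
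Let $v\ne\pm X_3$ be a unit vector. An eigenbasis of $\ric$ on $v^\perp$ consists of the normalised projection $e_1$ of $X_3$ to $v^\perp$, and $e_2=v\times e_1$. We compute
$$|(\nabla_v\ric)(e_1,e_2)|=|\vartheta(e_1)\langle\nabla_vX_3,e_2\rangle|=\tfrac12\vartheta(e_1)^2>0.$$
So every nonvertical vector is chaotic, and Theorem \ref{thm2} applies to the nonvertical members of $\cg$. The vertical lines are parametrised by $x\in\rr^2$, with $\pi_t(x)=x$. For them the conclusion of Theorem \ref{thm3} is trivial, and the proof of Theorem \ref{thm2} applies unchanged. One of these two subfamilies has dimension $\dim\cg$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The projection is Lipschitz, so $\dim m_0\le\min\{3,\dim m\}$. By invariance and Fubini's theorem, $m$-almost every vector is chaotic. In a flow box, $m$ is equivalent to a product $\mu\times\mathcal L^1$. Let $E$ be a Borel set with $m_0(E)>0$. Then $\mu(Z_j)>0$ for one of the sets $Z_j$ above. The tangent vectors of the family $\{\gz_x \ | \ x\in Z_j\}$ have positive $m$-measure, so this family has dimension at least $\dim m-1$. Theorem \ref{thm2} gives $\dim E\ge\min\{3,\dim m\}$.
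\end{proof}

\begin{thebibliography}{99}

\bibitem{b91} J. Bourgain, $L^p$-estimates for oscillatory integrals in several variables, Geom. Funct. Anal. 1 (1991), 321--374.

\bibitem{cpz25} A. Cohen, C. Pohoata and D. Zakharov, Lower bounds for incidences, Invent. Math. 240 (2025).

\bibitem{dggz24} S. Dai, L. Gong, S. Guo and R. Zhang, Oscillatory integral operators on manifolds and related Kakeya and Nikodym problems, Camb. J. Math. 12 (2024).

\bibitem{eh43} S. Eilenberg and O. G. Harrold, Jr., Continua of finite linear measure I, Amer. J. Math. 65 (1943), 137--146.

\bibitem{fo23} K. F\"assler and T. Orponen, A note on Kakeya sets of lines and $SL(2)$ lines, arXiv:2210.09955.

\bibitem{glx25} C. Gao, D. Liu and Y. Xi, Curved Kakeya sets and Nikodym problems on manifolds, preprint, 2025.

\bibitem{hs12} M. Hochman and P. Shmerkin, Local entropy averages and projections of fractal measures, Ann. of Math. 175 (2012), 1001--1059.

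\bibitem{jjl05} E. J\"arvenp\"a\"a, M. J\"arvenp\"a\"a and M. Leikas, (Non)regularity of projections of measures invariant under geodesic flow, Comm. Math. Phys. 254 (2005), 695--717.

\bibitem{kov17} A. K\"aenm\"aki, T. Orponen and L. Venieri, A Marstrand-type restricted projection theorem in $\rr^3$, arXiv:1708.04859.

\bibitem{klt00} N. H. Katz, I. \L aba and T. Tao, An improved bound on the Minkowski dimension of Besicovitch sets in $\rr^3$, Ann. of Math. 152 (2000), 383--446.

\bibitem{kwz23} N. H. Katz, S. Wu and J. Zahl, Kakeya sets from lines in $SL_2$, Ars Inven. Anal. (2023).

\bibitem{ll03} F. Ledrappier and E. Lindenstrauss, On the projections of measures invariant under the geodesic flow, Int. Math. Res. Not. (2003), 511--526.

\bibitem{l22} J. Liu, On the dimension of Kakeya sets in the first Heisenberg group, Proc. Amer. Math. Soc. 150 (2022); arXiv:2106.11937.

\bibitem{ms97} W. P. Minicozzi II and C. D. Sogge, Negative results for Nikodym maximal functions and related oscillatory integrals in curved space, Math. Res. Lett. 4 (1997), 221--237.

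\bibitem{n25} A. Nadjimzadah, New curved Kakeya estimates, preprint, 2025.

\bibitem{s99} C. D. Sogge, Concerning Nikodym-type sets in 3-dimensional curved spaces, J. Amer. Math. Soc. 12 (1999), 1--31.

\bibitem{wz25} H. Wang and J. Zahl, Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions, arXiv:2502.17655.

\bibitem{w95} T. Wolff, An improved bound for Kakeya type maximal functions, Rev. Mat. Iberoamericana 11 (1995), 651--674.

\end{thebibliography}

\end{document}
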